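\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Cl}{\mathcal{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\title{\textbf{Continuity of the phase transition for constrained-degree percolation in dimensions three and higher}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study constrained-degree percolation on $\Z^d$, $d\geq3$, with i.i.d.\ constraints of arbitrary law $\rho$. We prove that the percolation probability is jointly continuous in $\rho$ and in the time $t<1$. In particular, there is no infinite cluster at the critical time whenever that time is smaller than one. The model has dependence of infinite range, and in general it has neither positive association nor finite energy. The proof uses no correlation inequality. It combines a bound on exploration martingales, an almost optimal lower bound on the volume of crossing clusters, and a coarse-graining argument. Without constraints, it gives a new proof that $\theta(p_c)=0$ for Bernoulli percolation in every dimension $d\geq3$.
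\end{abstract}
{\footnotesize Keywords: constrained-degree percolation; critical percolation; continuity; martingales; renormalization}

\section{Introduction}

Constrained-degree percolation goes back to the thesis \cite{Te}. Every edge of a graph makes a single attempt to open, at a random time, and the attempt is refused if one of its end-vertices already has as many open edges as it is allowed. This rule creates dependence at all distances, and it destroys both the FKG inequality and the finite energy property.

For a constant constraint $\kappa$, both phases are by now well understood. The critical time $t_c$ is smaller than one on the square lattice when $\kappa=3$ \cite{LSSST}. The same holds on $\Z^d$ in many cases, including $10\leq\kappa<2d$ and $(d,\kappa)=(3,5)$ \cite{HL}. Connection probabilities decay exponentially for $t<t_c$ \cite{HS}. On $(t_c,1)$, the infinite cluster is unique and the percolation probability is continuous \cite{APSST}. Random constraints were introduced by Sanchis, dos Santos and Silva \cite{SSS}. They proved that local events have continuous probabilities, and that percolation on $\Z^2$ survives small perturbations of the particular parameters $\kappa\equiv3$, $t=1$.

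These works leave out the critical point. Does percolation \emph{always} survive a small perturbation of the parameters, or can the constraints make the infinite cluster appear with a jump?

Even for Bernoulli percolation, this question remained open in dimensions $3\leq d\leq10$ until 2026. Kozma and Nitzan \cite{KN} reduced it to the gluing inequality
\[
\P(x\lr T)\geq \P(x\lr A)\,\min_{a\in A}\P(a\lr T),
\]
and the problem was then solved along this route \cite{Le}; see also \cite{BR,Go,OA1,OA2}. There are related results for the random-cluster model \cite{JLS} and for long-range percolation \cite{Pe}, and a criterion for positively associated planar models \cite{Ba}. The proofs of the gluing inequality that we know rely on the fact that conditioning on a cluster can only hinder connections outside it. With constraints this is false, because a closed edge leaves room for its neighbors.

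We show that the transition of the constrained model is continuous in all dimensions $d\geq3$, for every law of the constraints. In place of the gluing inequality we use a weaker statement, with a logarithmic loss, which is stable under local dependence. Most of the work consists in overcoming that loss.

\subsection{The Model}

Let $\rho=(\rho_0,\dots,\rho_{2d})$ be a probability vector. The vertices $v\in\Z^d$ carry i.i.d.\ \emph{constraints} $\kappa_v$ with law $\rho$. Independently, the nearest-neighbor edges $e$ carry i.i.d.\ \emph{clocks} $U_e$, uniform on $[0,1]$. Initially no edge is open. The edge $e$ opens at time $U_e$ if each of its end-vertices $w$ then has fewer than $\kappa_w$ open edges; otherwise it stays closed forever. Let $\omega_t$ be the configuration at time $t$ and $\P_{\rho,t}$ its law. Put
\[
\theta(\rho,t)=\P_{\rho,t}(0\lr\infty),\qquad t_c(\rho)=\sup\{t\in[0,1]:\theta(\rho,t)=0\}.
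\]

\begin{thm}\label{main}
Let $d\geq3$. The function $(\rho,t)\mapsto\theta(\rho,t)$ is continuous at every point with $t<1$. In particular, for every $\rho$ with $t_c(\rho)<1$,
\[
\theta(\rho,t_c(\rho))=0.
\]
\end{thm}

The theorem covers constant constraints, such as $\kappa\equiv5$ on $\Z^3$. The case $\rho_{2d}=1$ is Bernoulli bond percolation, where the result is known and only the proof is new. We make no claim about $d=2$ or about the terminal time $t=1$.

\subsection{Organization}

In Section \ref{sec:mart} we explore a cluster and bound the resulting change in many connection probabilities at once. This is the only place where the details of the dynamics matter. In Section \ref{sec:vol} we deduce that, if $\theta(\rho,t)>0$, then a cluster crossing a box of radius $r$ typically has at least $r^d/(\log\log r)^C$ vertices in that box. Both sections apply to all $d\geq2$. In Section \ref{sec:main} we assume $d\geq3$, derive a finite-size criterion, and prove Theorem \ref{main}.

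\section{A Martingale Inequality}\label{sec:mart}

Fix $t\in(0,1)$ and $\rho$ with $\rho_0+\rho_1<1$. The positive constants $c,C$ may depend on $d,\rho,t$ and may change from line to line. We write $|x|$ for the supremum norm, and set
\[
B_r(x)=\{y:|y-x|\leq r\},\qquad B_r^+(x)=B_{r+\lceil\sqrt r\rceil}(x),\qquad \eps_r=e^{-\sqrt r}.
\]
The event $\{S\lr S'\text{ in }D\}$ requires an open path, possibly of length zero, with all its vertices in $D$. Let $\Cl_r(x)$ be the set of vertices joined to $x$ in $B_r(x)$, with $\Cl_{-1}(x)=\emptyset$. We omit $x$ when it is the origin. An edge \emph{touches} a set if it has an end-vertex in it.

A \emph{chain} is a sequence of distinct edges in which consecutive edges share a vertex. It is \emph{decreasing} or \emph{monotone} if its clocks are. By a union bound,
\begin{equation}\label{chains}
\P(\text{a monotone chain of length $\ell$ starts at a given vertex})\leq 2(4d)^\ell/\ell!.
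\end{equation}
The state of an edge $e$ is determined by the clocks and constraints along the decreasing chains that start with $e$. Hence the model is well defined.

Call an edge \emph{feasible} if $U_e\leq t$, and call a vertex $w$ \emph{slack} if it has at most $\kappa_w$ feasible edges. A refused attempt has no effect, and a slack vertex refuses no attempt. This gives two rules.
\begin{enumerate}
\item[R-1.] Making a closed edge infeasible does not change $\omega_t$.
\item[R-2.] Suppose that we alter finitely many constraints and clocks, and that the altered vertices and the end-vertices of the altered edges are slack both before and after. Then an altered edge is open if and only if it is feasible, and all other edges keep their states.
\end{enumerate}

We now extract some independent edges from the model. Independently of everything else, give each vertex $w$ a \emph{pointer} $\pi_w$, uniform among the $2d$ edges at $w$ and a blank symbol. Give each edge an independent Bernoulli \emph{coin} $\xi_e$ with parameter $t$. We call $\eta=(\kappa,U,\pi)$ the \emph{environment}. An edge $e$ is a \emph{gate} if each of its end-vertices $w$ has $\pi_w=e$ and has at most $\kappa_w-1$ feasible edges other than $e$. Set
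\[
\omega(e)=\xi_e\ \text{ if $e$ is a gate},\qquad \omega(e)=\omega_t(e)\ \text{ otherwise}.
\]
The edges pointed at from both ends form a matching, and the clocks outside this matching decide which of them are gates. By R-2, the clock of a gate affects only its own state. Thus $\omega$ has the law of $\omega_t$. From now on connections refer to $\omega$, and $\P$ is the product law of $(\eta,\xi)$.

A \emph{state} is a product measure $\Q$ obtained from $\P$ by fixing finitely many variables, the fixed clocks being distinct. A set of vertices is \emph{fresh} for $\Q$ if no variable of these vertices, or of the edges touching them, is fixed. By \eqref{chains},
\begin{equation}\label{tv}
|\Q(A)-\P(A)|\leq C\eps_r\quad\text{if $B_r^+(x)$ is fresh and $A$ depends only on $\omega$ in $B_r(x)$.}
\end{equation}

A \emph{setting} $(\Q,D,O,T)$ consists of a state, a finite domain $D$, a set $O\subset D$ and a target set $T$. The target may be random, independent of $(\eta,\xi)$. Put
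\[
\Phi=\{O\lr T\text{ in }D\}.
\]
An event is \emph{admissible} if it has the form $\{S\lr S'\text{ in }D'\}\setminus\Phi$ with $S'\subset T$ and $D'\subset D$. The sets $S,S'$ may also be random, with $(S,S',T)$ independent of $(\eta,\xi)$.

The \emph{exploration} from $x$ is defined as follows. Order $\Z^d$ by distance from $x$, breaking ties by a fixed rule. Let $v_1=x$, and let $v_n$ be the first vertex outside $\{v_1,\dots,v_{n-1}\}$ that is joined to this set by an open edge, if there is one. Let $\mathrm{Dec}(v)$ be the set of vertices on decreasing chains that start at $v$. At step $n$ we reveal the coins of the edges at $v_n$ and, for every $w\in\mathrm{Dec}(v_n)$, the variables $\kappa_w$, $\pi_w$ and the clocks at $w$. This can be done by querying one variable at a time, and it determines $\omega_t$ and $\omega$ on the edges at $v_n$.

Let $\F^n$ be the information revealed in $n$ steps. Let $\G^n\supset\F^n$ be generated by $T$, the whole environment, and the coins at $v_1,\dots,v_n$. The exploration exhausts $\Cl_u(x)$ before it leaves $B_u(x)$. We write $\F_u$ and $\G_u$ for the two $\sigma$-fields at the stopping time $|\Cl_u(x)|$. Note that $\Q_u=\Q(\,\cdot\mid\F_u)$ is again a state. Finally, put
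\[
\Delta(u,u';E)=\E_\Q\Big[\one_E\big(\Q(\Phi\mid\G_{u'})-\Q(\Phi\mid\G_u)\big)^2\Big],
\]
and omit $E$ when it is the sure event. The quantity $\Delta(u,u')$ is additive over consecutive intervals, and it is at most one.

\begin{thm}\label{mart}
Consider a setting in which $B_r^+(x)$ is fresh, lies in $D$, and meets $O$ exactly in $x$. Let $(Z_i)_{i\in I}$ be finitely many admissible events, let $-1\leq u\leq u'\leq r$, and let $E$ be an event determined by the set $\Cl_u(x)$. Then, for all $\lambda>0$ and $\nu\geq1$,
\[
\Q\Big(E,\ \#\big\{i:|\Q(Z_i\mid\F_{u'})-\Q(Z_i\mid\F_u)|\geq\lambda\big\}\geq\nu\Big)
\leq \frac{C}{\lambda^2}\log\Big(2+\frac{|I|}{\nu}\Big)\big(\Delta(u,u';E)+\eps_r\big).
\]
\end{thm}

Here is the argument for Bernoulli percolation. If an edge at the cluster of $x$ is pivotal for an admissible event, then its other end is joined to $T$, so it is also pivotal for $\Phi$. The increments of all the martingales $\Q(Z_i\mid\F^n)$ are therefore dominated by those of a single martingale, and taking the maximum over $i$ costs only a logarithm.

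With constraints, a revealed variable acts at a distance. Lemma \ref{zones} confines this action to monotone chains, and Lemma \ref{surgery} turns it into a pivotal gate. The idea of paying for a modification with the factorial in \eqref{chains} is taken from the pivotality transfer of Hartarsky and Silva \cite{HS}. Shielding a modification by deleting refused edges appears there and in \cite{APSST}.

In both lemmas $T$ is deterministic and $r\geq64$. Fix a sequence $\mathbf v=(v_1,\dots,v_n)$ in $B_r(x)$, and let $E_{\mathbf v}\in\F^{n-1}$ be the event that the exploration begins with $\mathbf v$. Write $v=v_n$ and $\Sigma=\{v_1,\dots,v_{n-1}\}$. A \emph{zone} is a connected set $P$ with $v\in P$, $P\cap\Sigma=\emptyset$ and $|P|\leq\sqrt r-2$.

Let $X=(\eta,\xi)$ and $\tilde X$ be independent with law $\Q$. On $E_{\mathbf v}$, exchange between them the variables of $X$ that are first revealed at step $n$, and call the result $(X',\tilde X')$. These variables are selected by successive queries, so the exchange preserves $E_{\mathbf v}$ and the law of the pair on it. Let $\mathcal L$ be the event that $X$ has a monotone chain of length $\lfloor\sqrt r/4\rfloor$ in $B_r^+(x)$.

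\begin{lemma}\label{zones}
On $E_{\mathbf v}\setminus\mathcal L$, every edge $f$ on which $\omega(X)$ and $\omega(X')$ differ lies in a zone $P$ that contains an $X$-monotone chain of length at least $|P|/2-1$.
\end{lemma}

\begin{proof}
Edges touching $\Sigma$ have the same clock, and the same values of $\omega_t$ and $\omega$, in $X$ and $X'$. Let $\Sigma'$ consist of $v$ and the vertices of $\mathrm{Dec}(v)\setminus\bigcup_{i<n}\mathrm{Dec}(v_i)$. Every exchanged variable belongs to a vertex of $\Sigma'$ or to an edge touching $\Sigma'$. Each $w\in\Sigma'$ is reached from $v$ by a decreasing chain, possibly empty, that avoids $\Sigma$. Indeed, a chain to $w$ that touches $v_i$ would show that $w\in\mathrm{Dec}(v_i)$.

We claim that a decreasing chain, possibly empty, leads from $f$ to an edge $f'$ touching $\Sigma'$, and that this chain and $f'$ avoid $\Sigma$. If $f$ touches $\Sigma'$, take $f'=f$. Suppose it does not. If $f$ is a gate in only one of $X,X'$, then an adjacent edge has different clocks in the two, and we take it as $f'$. Otherwise $\omega_t(f)$ differs. Then some edge adjacent to $f$ is open just before time $U_f$ in exactly one of the two processes, so it avoids $\Sigma$. If it touches $\Sigma'$, take it as $f'$. If not, it has the same clock in both processes, this clock is smaller than $U_f$, and its value of $\omega_t$ differs. We then repeat the argument from this edge. Decreasing chains are finite, so the claim follows.

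Let $P$ consist of $v$ and the vertices of $f'$ and of the two chains. If the chains have lengths $\ell_1,\ell_2$, then $|P|\leq\ell_1+\ell_2+2$. Outside $\mathcal L$ both lengths are less than $\sqrt r/4$, so $P$ is a zone.
\end{proof}

\begin{lemma}\label{surgery}
Let $P$ be a zone and $\Theta_P=\{P\lr T\text{ in }D\}\setminus\Phi$. Let $\mathcal M$ be an event determined by $\tilde X$ and by the clocks of $X$ on the edges inside $P$. Then
\[
\E_\Q\big[\one_{E_{\mathbf v}\cap\mathcal M}\,\Q(\Theta_P\mid\G^{n-1})^2\big]\leq C^{|P|}\,\Q(\mathcal M)\,\E_\Q[\Psi],
\qquad\text{where }\ \Psi=\one_{E_{\mathbf v}}\mathrm{Var}_\Q\big(\Q(\Phi\mid\G^n)\bigm|\G^{n-1}\big).
\]
\end{lemma}

\begin{proof}
Fix $\eta$ and the coins at $\Sigma$ so that $E_{\mathbf v}$ holds, and suppose that $q=\Q(\Theta_P\mid\G^{n-1})$ is positive. Let $\bar P\subset B_r^+(x)$ be the set of vertices within graph distance $2$ of $P$.

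On $\Theta_P$ there is a vertex $y\in P$ that either lies in $T$, or has an open edge $f$ whose other end is joined to $T$ in $D\setminus P$. There are at most $C^{|P|}$ choices for $y$, for $f$ (absent in the first case), and for the restriction $\zeta$ of $\omega$ to the edges touching $\bar P$. Fix a choice for which the corresponding event $\Theta\subset\Theta_P$, regarded as an event of the remaining coins, has probability at least $C^{-|P|}q$. Since $v\lr x$ and $\Phi$ fails, we have $y\neq v$. Choose a path $\gamma$ in $P$ from $v$ to $y$, and let $e$ be its first edge. If $n>1$, choose also an open edge $f_0$ from $\Sigma$ to $v$. We modify $\eta$ in four stages.
\begin{enumerate}
\item[(a)] Make each gate touching $\bar P$ feasible if it is open in $\zeta$, and infeasible otherwise. By R-2, $\omega_t$ now equals $\zeta$ on the edges touching $\bar P$, and is unchanged elsewhere.
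\item[(b)] Make infeasible all $\zeta$-closed edges that touch $P$ or a neighbor of $P$. By R-1, $\omega_t$ is unchanged. The vertices of $P$ and their neighbors are now slack.
\item[(c)] Give each vertex of $P$ a constraint at least $2$. Among the edges touching $P$, make $f$, $f_0$ and those of $\gamma$ feasible, and all others infeasible. Rule R-2 applies.
\item[(d)] Let both end-vertices of $e$ point at $e$, and make all other pointers in $\bar P$ blank.
\end{enumerate}

Now $e$ is the only gate touching $\bar P$. An edge that does not touch $\bar P$ keeps its status as a gate or a non-gate. Indeed, a clock at a vertex outside $\bar P$ changes only in stage (a), and such a vertex points at an edge touching $\bar P$.

For coins in $\Theta$, the new configuration therefore agrees with the old one on all edges that do not touch $P$. Among the edges touching $P$, the open ones are $f$, $f_0$, those of $\gamma$ other than $e$, and $e$ itself if $\xi_e=1$. At $\Sigma$ we have only closed edges leading to $P$, and we have kept $f_0$. Hence $E_{\mathbf v}$ still holds.

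Moreover, $e$ is now pivotal for $\Phi$ on $\Theta$. If $e$ is open, then $x\lr v\lr y\lr T$. Suppose that $e$ is closed. Since $O\cap P\subset\{v\}$, an open path from $O$ can enter $P\setminus\{v\}$ only through $f$, and until then it is open in the old configuration. In the old configuration, $O$ is joined neither to $T$ nor to the outer end of $f$. So $\Phi$ fails. The coin $\xi_e$ is revealed at step $n$, and therefore
\[
\Psi\geq t(1-t)\,C^{-2|P|}q^2\qquad\text{in the modified environment.}
\]

The modification follows one of at most $C^{|P|}$ \emph{plans}. A plan specifies a set $J$ of at most $C|P|$ unfixed variables, which includes all clocks inside $P$, and a range of probability at least $c$ for each of them. The last bound holds for all values in these ranges. Consequently,
\[
\one_{E_{\mathbf v}}\,q^2\leq C^{|P|}\sum_{\text{plans}}\E_\Q[\Psi\mid\text{the variables of $X$ outside }J].
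\]
Each term on the right is independent of $\mathcal M$. Multiply by $\one_{\mathcal M}$ and take expectations.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mart}]
By increasing $C$ we may assume $r\geq64$. Put $\delta_n=\max_i|\Q(Z_i\mid\F^n)-\Q(Z_i\mid\F^{n-1})|$. We first show that
\begin{equation}\label{qv}
\E_\Q\Big[\one_E\sum_{|\Cl_u(x)|<n\leq|\Cl_{u'}(x)|}\delta_n^2\Big]\leq C\big(\Delta(u,u';E)+\eps_r\big).
\end{equation}
By Jensen's inequality, it suffices to do this when $T$ and the sets defining the $Z_i$ are deterministic. On $E_{\mathbf v}$ we have
\[
\Q(Z_i\mid\F^n)-\Q(Z_i\mid\F^{n-1})=\E_\Q\big[\one_{Z_i}(X)-\one_{Z_i}(X')\bigm|\F^n\big].
\]
If the two indicators differ, then $\Phi$ or $Z_i\cup\Phi$ holds in one configuration and fails in the other. In the latter $\Phi$ fails, and some path in $D$ starting from $T$ is open only in the former. Apply Lemma \ref{zones} to the first edge of this path on which the configurations differ. Outside $\mathcal L$, we obtain a zone $P$ such that $X$ or $X'$ belongs to $\Theta_P$, and such that the following event $\mathcal M_P$ occurs: some chain in $P$ of length $\lceil|P|/2\rceil-1$ becomes monotone when each of its edges is given a suitable one of its two clocks, from $X$ or from $\tilde X$. Thus, on $E_{\mathbf v}$,
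\[
\delta_n\leq\Q(\mathcal L\mid\F^n)+\sum_P\Q(\mathcal M_P,\ X\in\Theta_P\mid\F^n)+\sum_P\Q(\mathcal M_P,\ X'\in\Theta_P\mid\F^n).
\]

Condition further on both environments and on the coins of $X$ at $v_1,\dots,v_n$. The conditional probability of $\{X\in\Theta_P\}$ is $\Q(\Theta_P\mid\G^n)$. This is at most $C\,\Q(\Theta_P\mid\G^{n-1})$, because a step reveals at most $2d$ coins. The conditional probability of $\{X'\in\Theta_P\}$ is $\Q(\Theta_P\mid\G^{n-1})$ evaluated at $X'$, and the exchange preserves $\mathcal M_P$. By Jensen's inequality and Lemma \ref{surgery}, each summand therefore has second moment at most $C^{|P|}\Q(\mathcal M_P)\E_\Q[\Psi]$ on $E_{\mathbf v}$.

There are at most $C^\ell$ zones of size $\ell$, and each has $\Q(\mathcal M_P)\leq C^\ell/(\lceil\ell/2\rceil-1)!$. Minkowski's inequality gives
\[
\E_\Q[\one_{E_{\mathbf v}}\delta_n^2]\leq C\,\Q(E_{\mathbf v}\cap\mathcal L)+C\,\E_\Q[\Psi].
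\]
The sequence $\mathbf v$ decides whether $|\Cl_u(x)|<n\leq|\Cl_{u'}(x)|$ and, if so, whether $E$ holds. Sum over the sequences for which both are true. The first terms add up to at most $C|B_r|\Q(\mathcal L)\leq C\eps_r$, by \eqref{chains}. The second terms add up to $C\Delta(u,u';E)$. This proves \eqref{qv}.

For $p\geq2$, the function $\varphi=\|\cdot\|_p^2$ satisfies $\varphi(a+b)\leq\varphi(a)+\langle\nabla\varphi(a),b\rangle+(p-1)\varphi(b)$. This is the estimate behind Nemirovski's inequality; see \cite{DGVW}. Apply it at each step of the vector-valued martingale indexed by a set $I'\subset I$, with $p=2+\log(1+|I'|)$. The linear terms have mean zero, and the $p$-norm is comparable to the maximum norm. So \eqref{qv} yields
\[
\E_\Q\Big[\one_E\max_{i\in I'}|\Q(Z_i\mid\F_{u'})-\Q(Z_i\mid\F_u)|^2\Big]\leq C\log(2+|I'|)\big(\Delta(u,u';E)+\eps_r\big).
\]
Let $I'$ contain each index independently with probability $1/\nu$. It meets any set of at least $\nu$ indices with probability at least $1-1/e$. Markov's inequality and the concavity of the logarithm finish the proof.
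\end{proof}

We also need a non-adaptive version of $\Delta$. For a set $\Omega$ of vertices, let $\xi_\Omega$ denote the coins of the edges touching $\Omega$, and put
\[
\sigma_\Q(\Phi,\Omega)=\big\|\Q(\Phi\mid\eta,T,\xi_\Omega)-\Q(\Phi\mid\eta,T)\big\|_{L^2(\Q)}.
\]
This is a seminorm of $\one_\Phi$. It increases with $\Omega$ and is at most $\Q(\Phi)^{1/2}$. It has the following properties.
\begin{enumerate}
\item[S-1.] $\Delta(u,u')\leq\sigma_\Q(\Phi,B_{u'}(x))^2$.
\item[S-2.] If no edge touches two of the sets $\Omega_i$, then $\sum_i\sigma_\Q(\Phi,\Omega_i)^2\leq1$.
\item[S-3.] $\E_\Q\big[\sigma_{\Q_u}(\Phi,B_{u'}(x)\setminus B_{u+1}(x))^2\big]\leq\sigma_\Q(\Phi,B_{u'}(x))^2-\sigma_\Q(\Phi,B_u(x))^2$.
\end{enumerate}
Property S-1 is Jensen's inequality, and S-2 is Bessel's inequality. For S-3, let $\Omega=B_{u'}(x)\setminus B_{u+1}(x)$. The coins $\xi_\Omega$ are independent of $(\eta,T,\xi_{B_u(x)})$. Hence $\Q(\Phi\mid\G_u,\xi_\Omega)-\Q(\Phi\mid\G_u)$ is the conditional expectation, given $(\G_u,\xi_\Omega)$, of $\Q(\Phi\mid\eta,T,\xi_{B_{u'}(x)})-\Q(\Phi\mid\eta,T,\xi_{B_u(x)})$, and Jensen's inequality applies again.

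In any setting, define
\[
N(a)=\Q(a\lr T\text{ in }D,\ O\nlr T\text{ in }D).
\]

\begin{corollary}\label{glue}
Suppose that $B_r^+(x)$ is fresh and lies in $D\setminus O$. For all $\lambda\in(0,1]$ and $\nu\geq1$,
\[
\Q\big(\#\{a\in\Cl_r(x):N(a)\geq\lambda\}\geq\nu\big)\leq\frac{C}{\lambda^2}\log\Big(2+\frac{r^d}{\nu}\Big)\big(N(x)+\sigma_\Q(\Phi,B_r(x))^2+\eps_r\big).
\]
\end{corollary}

\begin{proof}
We may assume $\lambda\geq2N(x)$. Add $x$ to $O$. This enlarges $\Phi$ by an event of probability $N(x)$. So $N$ decreases by at most $\lambda/2$, and $\sigma_\Q^2$ becomes at most $2\sigma_\Q^2+2N(x)$. For $a\in\Cl_r(x)$, the event defining the new $N(a)$ has probability zero given $\F_r$. Apply Theorem \ref{mart} with $u=-1$ and $u'=r$, and then S-1.
\end{proof}

\begin{remark}
For $O=\emptyset$ and $\nu=1$, the corollary gives
\[
\P\big(x\lr A\text{ in }B_r(x)\big)\,\min_{a\in A}\P(a\lr T)^2\leq C\log(2+r)\,\big(\P(x\lr T)+\eps_r\big).
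\]
This is the weak form of the Kozma--Nitzan inequality mentioned in the introduction.
\end{remark}

\section{Volume of Crossing Clusters}\label{sec:vol}

From now on we assume that $t<1$ and $\theta=\theta(\rho,t)>0$. This forces $t>0$ and $\rho_0+\rho_1<1$. Let $\A_r(x)$ be the event that $\Cl_r(x)$ contains a vertex at distance $r$ from $x$, so that $\P(\A_r)\geq\theta$. Define
\[
V(r)=\max\{\nu:\P(|\Cl_r|\geq\nu)\geq\theta/4\}.
\]
This function is non-decreasing, and $r\leq V(r)\leq(3r)^d$.

\begin{thm}\label{volume}
For all large $r$, we have $V(r)\geq r^d(\log\log r)^{-C}$.
\end{thm}

An \emph{$h$-ghost} is a random set that contains each vertex with probability $h$, independently of all other vertices and of everything else. The idea of the proof is as follows. Take as target a ghost so sparse that a crossing cluster often misses it. The cluster then passes through a point where $N$ is small. By Corollary \ref{glue}, such points spread along fresh clusters, and the symmetries of $\Z^d$ make them much more numerous than $V(r)$, unless $V(r)$ is already close to $r^d$. Only a cluster of comparable volume can cut that many points off from the ghost. Hence $V$ grows faster than $r^d$ until it almost reaches $r^d$.

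We run this argument twice. Let $s=s(r)=\lfloor r/(\log r)^{10}\rfloor$. Let $\Lambda=\Lambda(r)$ be either $\lceil C_0\log r\rceil$ or $\lceil C_0\log\log r\rceil$, and assume that
\begin{equation}\label{hyp}
V(s(r))\geq r^de^{-\Lambda(r)}\qquad\text{for all large }r.
\end{equation}
The first choice satisfies this trivially with $C_0=d$. Constants may now depend on $C_0$. We use \eqref{hyp} only through the bound $\log(2+R^d/V(s))\leq C\Lambda$, valid for $R\leq r(\log r)^{20}$. We also use the levels and shells
\[
u_j=12jr,\qquad S_j=\{a:u_j+5r\leq|a|\leq u_j+7r\}.
\]

\begin{lemma}\label{chances}
The following hold for all large $r$.
\begin{enumerate}
\item[(i)] For $j\leq(\log r)^{10}$, we have $\P\big(\A_{u_j+7r},\ |\Cl_{u_j+7r}\cap S_j|<V(s)\big)\leq r^{-2}$.
\item[(ii)] Let $g$ be a ghost with $m=\P(\Cl_r\cap g\neq\emptyset)\geq1/r$. For $k\leq(\log r)^{10}$,
\[
\P(\A_{12kr},\ \Cl_{12kr}\cap g=\emptyset)\leq\exp(-ckm^2/\Lambda)+1/r.
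\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g,m,k$ be as in (ii). Suppose that $\nu\geq1$ and $\chi\geq0$ satisfy
\[
\P\big(\A_{u_j+7r},\ |\Cl_{u_j+7r}\cap S_j|<\nu\big)\leq\chi\qquad\text{for all }j<k.
\]
Let $E_j=\A_{u_j}\cap\{\Cl_{u_j}\cap g=\emptyset\}$ and $p_j=\P(E_j)$. Condition on $g\cap B_{u_j}$, so that $E_j$ is determined by $\Cl_{u_j}$. Use the setting $(\P,B_{u_{j+1}},\{0\},g\setminus B_{u_j})$, the levels $u=u_j$ and $u'=u_j+7r$, and the events
\[
Z_a=\{a\lr T\text{ in }B_r(a)\}\setminus\Phi,\qquad a\in S_j.
\]
After averaging over $g\cap B_{u_j}$, we have $\Delta(u,u';E_j)\leq\P(E_j\cap\Phi)\leq p_j-p_{j+1}$. Markov's inequality also gives
\[
\P\big(E_j,\ \P(\Phi\mid\F_u)\geq m/4\big)\leq4(p_j-p_{j+1})/m.
\]
By \eqref{chains}, all the boxes $B_r^+(a)$ are fresh for $\P(\,\cdot\mid\F_u)$, except with probability $C\eps_r$. If they are fresh and $\P(\Phi\mid\F_u)<m/4$, then \eqref{tv} gives $\P(Z_a\mid\F_u)\geq m/2$ for all $a\in S_j$. On the other hand, $\P(Z_a\mid\F_{u'})=0$ for $a\in\Cl_{u'}$. Since $E_{j+1}\subset E_j\cap\A_{u'}$, Theorem \ref{mart} shows that
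\[
p_{j+1}\leq\Gamma\,(p_j-p_{j+1}+\eps_r)+\chi,\qquad\text{where }\ \Gamma=Cm^{-2}\log\big(2+(kr)^d/\nu\big).
\]
By induction,
\begin{equation}\label{pk}
p_k\leq(1+1/\Gamma)^{-k}+\Gamma\eps_r+\chi.
\end{equation}

We may always take $\nu=1$ and $\chi=0$. Do so with $s$ in place of $r$, with $k=\lfloor r/(12s)\rfloor$, and with a $1/V(s)$-ghost, for which $m\geq\theta/8$. This ghost misses a set of at most $V(s)$ points with probability at least $1/4$. Hence
\[
\P\big(\A_r,\ |\Cl_r|\leq V(s)\big)\leq\exp\big(-c(\log r)^9\big).
\]
On $\A_{u_j+7r}$, some $y\in\Cl_{u_j+7r}$ with $|y|=u_j+6r$ satisfies $\A_r(y)$, and then $\Cl_r(y)\subset\Cl_{u_j+7r}\cap S_j$. A union bound over $y$ proves (i). Part (ii) is \eqref{pk} with $\nu=V(s)$ and $\chi=r^{-2}$.
\end{proof}

Corollary \ref{glue} loses a factor $\Lambda$ for typical points of a cluster, and a factor $\log r$ for arbitrary points. The next lemma reaches points with a well-spread first coordinate while losing only $\Lambda$. Put $\alpha=1/(6d)$. A \emph{symmetry} is an automorphism of $\Z^d$ that fixes the origin.

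\begin{lemma}\label{step}
For each large $r$ there is a random vector $Y\in B_r$, with $\max_j\P(Y_1=j)\leq5/r$, that has the following property. For every $\lambda\in(0,1)$ there are $c_\lambda>0$ and $r_\lambda$ such that, if $r\geq r_\lambda$ and $B_r^+(x)\subset D\setminus O$ is fresh in a setting with
\[
N(x)\leq c_\lambda/\Lambda\qquad\text{and}\qquad\sigma_\Q(\Phi,B_r(x))^2\leq c_\lambda/\Lambda,
\]
then $\P(N(x+\phi Y)>\lambda)\leq\alpha$ for every symmetry $\phi$.
\end{lemma}

\begin{proof}
Let $u$ be a uniform integer in $[r/4,r/2]$. Given $u$, condition $\P$ on the event that $\Cl_u$ has a point with first coordinate $u$; this event has probability at least $\theta/(2d)$. Let $Y'$ be the lexicographically first such point. Independently, let $Y''$ be a uniform point of a copy of $\Cl_s$ conditioned on $|\Cl_s|\geq V(s)$. Set $Y=Y'+Y''$. Then $\P(Y_1=j)\leq5/r$ for all $j$, and $\P(Y''=y)\leq1/V(s)$ for all $y$.

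The hypotheses are invariant under symmetries, so we may take $\phi$ to be the identity. Add $x$ to $O$. For small $c_\lambda$, this lowers $N$ by at most $\lambda/3$, and now $\sigma_\Q(\Phi,B_r(x))^2\leq4c_\lambda/\Lambda$. Explore from $x$ under $\Q$, independently of $u$ and $Y''$. Let $a$ be the first point of $\Cl_u(x)$ with $a_1=x_1+u$, if there is one. Put $\alpha'=\alpha\theta/(8d)$. By \eqref{tv}, it suffices to show that
\begin{equation}\label{goal}
\Q\big(a\text{ exists},\ N(a+Y'')>2\lambda/3\big)\leq2\alpha'+o(1)
\end{equation}
as $r\to\infty$, uniformly over settings.

Let $w=u-4s$ and $\delta=(\log r)^{-3}$, and let $N_w$ be the function $N$ for the state $\Q_w$. Outside an event of probability $o(1)$, the following hold whenever $a$ exists.
\begin{itemize}
\item The box $B_s^+(a)$ is fresh for $\Q_w$. This follows from \eqref{chains}.
\item We have $\sigma_{\Q_w}(\Phi,B_s(a))^2\leq\delta$. Indeed, $B_s(a)\subset B_{u+s}(x)\setminus B_{w+1}(x)$. The bound in S-3 telescopes, and its average over $u$ is at most $Cs/r=o(\delta)$.
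\item We have $N_w(a)<\delta$. Indeed, $N_u(a)=0$, and the average of $\Delta(w,u)$ over $u$ is at most $Cs/r$. Theorem \ref{mart} with $\nu=1$ bounds the probability of failure by $C\delta^{-2}(s/r)\log r=o(1)$.
\end{itemize}
When these hold, apply Corollary \ref{glue} to $\Q_w$ at the point $a$, with radius $s$ and $\nu=1$. Together with \eqref{tv}, it shows that $N_w(a+Y'')\geq\lambda/3$ has probability at most $C\lambda^{-2}\delta\log r=o(1)$ over the choice of $Y''$.

It remains to compare $N_w$ with $N$. Apply Theorem \ref{mart} between the levels $-1$ and $w$, with $\nu=\alpha'V(s)$. Except with probability $C\lambda^{-2}c_\lambda+o(1)$, fewer than $\alpha'V(s)$ points $y\in B_r(x)$ have $|N_w(y)-N(y)|\geq\lambda/3$. In that case $a+Y''$ is one of them with probability at most $\alpha'$. Choosing $c_\lambda$ so that $C\lambda^{-2}c_\lambda\leq\alpha'$ proves \eqref{goal}.
\end{proof}

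\begin{lemma}\label{expand}
Let $Y$ be as in Lemma \ref{step}, and let $H,H'$ be finite non-empty sets. Suppose that $\P(x+\phi Y\in H')\geq1-\alpha$ for all $x\in H$ and all symmetries $\phi$. Then
\[
|H'|\geq c\,r^{1/2}|H|^{1-1/(2d)}.
\]
\end{lemma}

\begin{proof}
Call a line parallel to $\mathbf e_1$ \emph{rich} if it contains at least $\mu=\alpha r|H|/(5|H'|)$ points of $H'$, and \emph{poor} otherwise. There are at most $|H'|/\mu$ rich lines. Let $\bar Y=Y-2Y_1\mathbf e_1$ be the reflection of $Y$. Consider the points $x\in H$ for which $x+Y$ and $x+\bar Y$ both belong to $H'$ and lie on a poor line. Their expected number is at most
\[
\sum_{z\in H'\text{ on a poor line}}\P(z-2Y_1\mathbf e_1\in H')\leq|H'|\,\mu\,\frac5r=\alpha|H|.
\]
Hence there is a value $y$ of $Y$ such that $x+y$ lies on a rich line for all but $3\alpha|H|=|H|/(2d)$ points $x\in H$.

Repeat this in each coordinate direction and discard all the exceptional points. At least $|H|/2$ points remain, and each of their $d$ projections along the axes has size at most $|H'|/\mu$. The Loomis--Whitney inequality \cite{LW} gives $(|H|/2)^{d-1}\leq(|H'|/\mu)^d$, which is the claim.
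\end{proof}

\begin{lemma}\label{growth}
For all large $r$, with $\Lambda=\Lambda(r)$,
\[
V(\Lambda^{14}r)\geq\min\Big\{\Lambda^{15d}\,V(r),\ c\,r^{1/2}V(r)^{1-1/(2d)}\Big\}.
\]
\end{lemma}

\begin{proof}
Let $k=\Lambda^8$, and consider the scales $R=3^i\cdot12kr$ with $0\leq i<\log_3\Lambda$. If $V(3R)>3^{15d}V(R)$ for all of them, the first bound holds. So we may fix $R\in[12kr,12\Lambda^9r]$ with $V(3R)\leq3^{15d}V(R)$. Let $g$ be a $1/V(3R)$-ghost. By the choice of $R$, there is a constant $m>0$ such that
\[
\P(a\lr g\text{ in }B_{3R})\geq m\qquad\text{for all }a\in B_R.
\]
Set $\lambda=m\theta/48$. We explore from the origin in the setting $(\P,B_{3R},\{0\},g)$, and write
\[
N_u(a)=\P(a\lr g\text{ in }B_{3R},\ 0\nlr g\text{ in }B_{3R}\mid\F_u).
\]

\emph{Step 1: many points are cut off from the ghost.} Choose $j<k$ such that
\[
\Delta(u_j,u_{j+1})+\sigma_\P(\Phi,B_{u_{j+1}})^2-\sigma_\P(\Phi,B_{u_j})^2\leq2/k.
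\]
Let $\Q=\P(\,\cdot\mid\F_{u_j})$, $N=N_{u_j}$ and $\delta=c'\Lambda^{-3}$, where $c'$ is a small constant. Outside an event of probability $o(1)$, the following hold.
\begin{itemize}
\item The complement of $B_{u_j+r}$ is fresh for $\Q$, by \eqref{chains}.
\item We have $\sigma_\Q(\Phi,B_{u_{j+1}}\setminus B_{u_j+1})^2\leq\delta$, by S-3.
\item Fewer than $V(s)$ points $a\in S_j$ have $|N_{u_j+7r}(a)-N(a)|\geq\delta$. By Theorem \ref{mart}, this fails with probability at most $C\delta^{-2}\Lambda/k=o(1)$.
\item If $\A_R$ occurs, then $|\Cl_{u_j+7r}\cap S_j|\geq V(s)$, by Lemma \ref{chances}(i).
\end{itemize}
Suppose that these hold and that $\A_R$ occurs. Since $N_{u_j+7r}$ vanishes on $\Cl_{u_j+7r}$, some $x_0\in S_j$ has $N(x_0)<\delta$. Apply Corollary \ref{glue} to $\Q$ at $x_0$, with threshold $c_\lambda/\Lambda$ and $\nu=V(r)/2$. The resulting bound is at most $C\delta\Lambda^3/c_\lambda^2$, which is at most $\theta/8$ if $c'$ is small. By \eqref{tv}, $\Q(|\Cl_r(x_0)|\geq V(r))>\theta/8$. Hence the set
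\[
H=\{x\in B_r(x_0):N(x)\leq c_\lambda/\Lambda\}
\]
has at least $V(r)/2$ elements. Lemma \ref{step} applies at each of them. By Lemma \ref{expand}, the $\F_{u_j}$-measurable set $H'=\{a\in B_R:N(a)\leq\lambda\}$ has at least
\[
W=c\,r^{1/2}V(r)^{1-1/(2d)}
\]
elements. Since $\P(|\Cl_{3R}|>V(3R))<\theta/4$, we conclude that
\begin{equation}\label{fat}
\P\big(|H'|\geq W,\ |\Cl_{3R}|\leq V(3R)\big)\geq3\theta/4-o(1).
\end{equation}

\emph{Step 2: the cluster can meet a $1/W$-ghost.} Let $A$ be the intersection of $B_R$ with an independent $1/W$-ghost. Given $A$, put $p_A=\P(0\lr A\text{ in }B_{4R})$ and
\[
Z_a=\{g\lr a\text{ in }B_{3R}\}\setminus\{0\lr A\text{ in }B_{4R}\},\qquad a\in A.
\]
These events are admissible for the setting $(\P,B_{4R},\{0\},A)$, and $\P(Z_a)\geq m-p_A$. Let $\mathcal B$ be the event that $\P(Z_a\mid\F_{3R})<m/2$ for some $a\in A$. Then
\begin{equation}\label{bad}
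\P(\mathcal B\mid A)\leq C\log(2+|A|)\,(p_A+\eps_R).
\end{equation}
If $p_A>m/4$ this is trivial. Otherwise it follows from Theorem \ref{mart}, applied between the levels $-1$ and $3R$.

Suppose that $\mathcal B$ fails and $|\Cl_{3R}|\leq V(3R)$. Then no $a\in A$ lies in $\Cl_{3R}$. The ghost is independent on disjoint clusters, and it misses $\Cl_{3R}$ with probability at least $1/4$. Hence $N_{3R}(a)\geq m/8$ for every $a\in A$.

On the other hand, by \eqref{fat}, with probability at least $\theta/3$ we have both $A\cap H'\neq\emptyset$ and $|\Cl_{3R}|\leq V(3R)$. Let $a^*$ be the first point of $A\cap H'$. Since $u\mapsto N_u(a)$ is a non-negative martingale,
\[
\P\big(a^*\text{ exists},\ N_{3R}(a^*)\geq m/8\big)\leq8\lambda/m=\theta/6.
\]
Therefore $\P(\mathcal B)\geq\theta/6$. Except with probability $\theta/12$, we have $|A|\leq12|B_R|/(\theta W)$. In that case $\log(2+|A|)\leq C\Lambda$, because $W\geq cV(r)$. So \eqref{bad} gives $\E[p_A]\geq c/\Lambda$.

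\emph{Step 3: amplification.} Apply Lemma \ref{chances}(ii) at scale $4R$ to a $1/W$-ghost, with $\Lambda^4$ shells. By Step 2 and the bound $\Lambda(4R)\leq2\Lambda$, its right-hand side is $o(1)$. Thus, for $R'=48\Lambda^4R\leq\Lambda^{14}r$, the set $\Cl_{R'}$ meets this ghost with probability at least $\theta-o(1)$. A set of fewer than $\theta W/2$ points meets it with probability at most $\theta/2$. Hence $V(R')\geq\theta W/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{volume}]
Put $L(r)=r^d/V(r)$. For large $r$, Lemma \ref{growth} gives
\[
L(\Lambda^{14}r)\leq\max\big\{\Lambda^{-d}L(r),\ C\Lambda^{14d}L(r)^{1-1/(2d)}\big\}\leq\max\big\{L(r)/2,\ \Lambda^{C}\big\}.
\]
Start from a large $r_0$ and let $r_{i+1}=\Lambda(r_i)^{14}r_i$. Since $\Lambda$ is non-decreasing, $L(r_i)\leq\Lambda(r_i)^C$ for all large $i$. Since $V$ is non-decreasing, $L(r)\leq\Lambda(r)^{C+14d}$ for all large $r$.

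With $\Lambda=\lceil d\log r\rceil$, this shows that $V(r)\geq r^d(\log r)^{-C}$. Therefore \eqref{hyp} holds with $\Lambda=\lceil C_0\log\log r\rceil$ for some $C_0$. The same argument with this second choice proves the theorem.
\end{proof}

\section{Proof of the Main Result}\label{sec:main}

Let $d\geq3$, and keep the assumptions $t<1$ and $\theta>0$. We divide a large box into about $K^d$ blocks. By Theorem \ref{volume}, a few ghost points suffice to mark the large clusters. By Bessel's inequality, a typical block has influence at most of order $K^{-d/2}$ on the connections among these points. We deduce that a large cluster fails to advance by one block with probability at most $K^{-d/2+o(1)}$. Since $d/2>1$, it can then advance through $K$ blocks in a row. The square-root estimate is a block analogue of the two-cluster bound of Aizenman, Kesten and Newman \cite{AKN} and of its ghost-field form due to Hutchcroft \cite{Hu}.

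\subsection{The Finite-Size Criterion}

We let $R$ tend to infinity along a sequence on which
\begin{equation}\label{window}
\P(\A_{\lfloor R/\log R\rfloor})-\P(\A_R)\leq(\log R)^{-1/2}.
\end{equation}
Such a sequence exists. Indeed, for $R=(i!)^2$ the left-hand sides are summable in $i$, and the right-hand sides are not. Put
\[
K=(\log R)^{1/(2d)},\quad r=\lfloor R/K\rfloor,\quad\beta=(\log\log R)^{-C_1},\quad M=\lfloor\beta^3r\rfloor,\quad u=\lfloor M/4\rfloor,
\]
where $C_1\geq2$ is a constant chosen in the next lemma. The right-hand side of \eqref{window} equals $K^{-d}$, and every fixed power of $\log\log R$ is $K^{o(1)}$.

\begin{lemma}\label{axis}
If $C_1$ is large enough, then for large $R$ the set
\[
J=\{1\leq j\leq r/M:\ \P(jM\mathbf e_1\in\Cl_r)\geq2\beta\}
\]
has at least $\beta r/M$ elements.
\end{lemma}

\begin{proof}
Let $r'=\lfloor r/2\rfloor$. The box $B_{r'}$ meets at most $M(r+1)^{d-1}$ cosets of $M\Z\mathbf e_1$. By the Cauchy--Schwarz inequality, $\Cl_{r'}$ contains at least $|\Cl_{r'}|^2/(M(r+1)^{d-1})$ ordered pairs $(y,y')$ of points in the same coset. Each such pair satisfies $y'\in\Cl_r(y)$. Taking expectations and using Theorem \ref{volume},
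\[
\sum_{|j|\leq r/M}\P(jM\mathbf e_1\in\Cl_r)\geq\frac{\theta\,V(r')^2}{4M(r+1)^{2d-1}}\geq\frac{8\beta r}{M}.
\]
The terms with $j\geq1$ thus add up to at least $3\beta r/M$. Those outside $J$ contribute at most $2\beta r/M$.
\end{proof}

For $a\in\Z^d$ and $\mathbf e\in\{\pm\mathbf e_1,\pm\mathbf e_2\}$, we say that the pair $(a,\mathbf e)$ is \emph{blocked} if $\A_u(a)$ occurs and $a$ is not joined in $B_{3R}(a)$ to any of the points $a+jM\mathbf e$, $j\in J$.

\begin{lemma}\label{blocked}
The probability that $(a,\mathbf e)$ is blocked is at most $K^{-d/2+o(1)}$.
\end{lemma}

\begin{proof}
This probability does not depend on $a$. We bound its average over $a\in\mathcal W=(3r\Z)^d\cap B_{R/2}$, a set of at least $cK^d$ points. All connections below are in $D=B_{2R}$, which is contained in $B_{3R}(a)$.

Let $k=\lceil(\log\log R)^3\rceil$ and $h=1/V(\lfloor R/(12k)\rfloor)$, and let $g$ be the intersection of $D$ with an $h$-ghost. By Theorem \ref{volume}, $h|D|\leq K^{o(1)}$, and hence $\E|g|^2\leq K^{o(1)}$. Apply Lemma \ref{chances}(ii) with $k$ shells, $m\geq\theta/8$ and the second choice of $\Lambda$. It gives $\P(\A_R(x),\,x\nlr g)\leq K^{-d}$ for $x\in B_R$. Also, $u\geq R/\log R$ and $h|B_u|\leq K^{-d+o(1)}$. Together with \eqref{window}, these bounds show that
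\begin{equation}\label{armghost}
\P\big(\text{exactly one of $\A_u(x)$ and $\{x\lr g\}$ occurs}\big)\leq K^{-d+o(1)},\qquad x\in B_R.
\end{equation}

For $j\in J$, let $x_j=a+jM\mathbf e$. Using the exploration from $x_j$, define
\[
I_j=\big\{\P(a\in\Cl_r(x_j)\mid\F_u)\geq\beta\big\}.
\]
The definition of $J$ gives $\P(I_j)\geq\beta$. Intersect $I_j$ with the event that no decreasing chain of length $\lfloor u/2\rfloor$ starts in $B_u(x_j)$. The resulting events depend on disjoint sets of variables, and each has probability at least $\beta/2$. By Lemma \ref{axis}, the probability that no $I_j$ occurs is at most $e^{-1/(2\beta)}\leq K^{-d}$. Combining this with \eqref{armghost},
\begin{equation}\label{union}
\P\big((a,\mathbf e)\text{ is blocked}\big)\leq K^{-d+o(1)}+\sum_{j\in J}\E\sum_{q\in g}\P(I_j,\ a\lr q,\ x_j\nlr q\mid g).
\end{equation}

Fix $g$, $q\in g$ and $j$, and write $x=x_j$. Use the setting $(\P,D,\{x\},\{q\})$ and the admissible event $Z=\{a\lr q,\ x\nlr q\}$. If $a\in\Cl_r(x)$, then $\P(Z\mid\F_r)=0$. So Theorem \ref{mart} gives, for all $\lambda>0$,
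\[
\beta\,\P\big(I_j,\ \P(Z\mid\F_u)\geq\lambda\big)\leq\P\big(a\in\Cl_r(x),\ \P(Z\mid\F_u)\geq\lambda\big)\leq C\lambda^{-2}\big(\Delta(u,r)+\eps_r\big).
\]
Integrating this tail bound over $\lambda$, we get
\begin{equation}\label{tail}
\P(I_j\cap Z)\leq C\beta^{-1/2}\big(\Delta(u,r)+\eps_r\big)^{1/2}.
\end{equation}

For an increasing event $\Phi'$, write $\Delta[\Phi']$ for the quantity $\Delta(u,r)$ with $\Phi'$ in place of $\Phi$. Reveal the coins between $\G_u$ and $\G_r$ one at a time. Then $\Delta[\Phi']$ equals $t(1-t)$ times the expected sum of the squared conditional probabilities that the next edge is a gate pivotal for $\Phi'$.

Let $f$ be a gate pivotal for $\{x\lr q\}$. If $x\nlr g$ when $f$ is closed, then $f$ is pivotal for $\{x\lr g\}$. Otherwise $x$ is joined to some $q'\in g$ without using $f$, and $f$ is pivotal for $\{q'\lr q\}$. The triangle inequality and S-1 now give
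\[
\Delta[x\lr q]^{1/2}\leq\Delta[x\lr g]^{1/2}+\sum_{q'\in g}\sigma_\P(\{q'\lr q\},B_r(x)).
\]
Since $\A_u(x)\in\G_u$, the mean of $\Delta[x\lr g]$ over $g$ is at most the probability in \eqref{armghost}. For fixed $j$, no edge touches two of the boxes $B_r(a+jM\mathbf e)$, $a\in\mathcal W$. So, by S-2 and the Cauchy--Schwarz inequality, the average over $a$ of each term in the last sum is at most $|\mathcal W|^{-1/2}$.

Insert these bounds in \eqref{tail} and \eqref{union}. The average over $a$ of the double sum in \eqref{union} is at most
\[
C\,|J|\,\beta^{-1/2}\Big((\E|g|^2)^{1/2}K^{-d/2+o(1)}+K^{-d/2}\,\E|g|^2\Big)\leq K^{-d/2+o(1)}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{main}}

The probability of a local event is continuous in $(\rho,t)$ \cite[Theorem 3]{SSS}. This remains true when the constraint $2d$ is allowed, since by \eqref{chains} such a probability is a uniform limit of polynomials. Thus $\theta(\rho,t)=\inf_n\P_{\rho,t}(\A_n)$ is upper semicontinuous, and it is continuous wherever it vanishes. It remains to prove lower semicontinuity at a point with $t<1$ and $\theta(\rho,t)>0$. Fix such a point and $\eps>0$.

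Let $\Pi=(M\Z)^d$, and consider the coarse lattice $(R\Z)^2\times\{0\}^{d-2}$. Call one of its vertices $w$ \emph{good} if the following conditions hold.
\begin{enumerate}
\item[G-1.] For every $\mathbf e\in\{\pm\mathbf e_1,\pm\mathbf e_2\}$ and every $a\in\Pi$ within distance $r$ of the segment $[w,w+R\mathbf e]$, the pair $(a,\mathbf e)$ is not blocked in $\omega_t$.
\item[G-2.] No decreasing chain of length $R$ starts in $B_{5R}(w)$.
\end{enumerate}
Condition G-1 involves at most $C(R/M)(r/M)^{d-1}=K^{1+o(1)}$ pairs. By Lemma \ref{blocked} and \eqref{chains}, a union bound gives
\[
\P(w\text{ is not good})\leq K^{1-d/2+o(1)},
\]
which tends to zero because $d\geq3$.

Whether $w$ is good is determined by the clocks and constraints in $B_{7R}(w)$. The good vertices therefore form a $15$-dependent site percolation on a copy of $\Z^2$, whatever the values of $R$, $\rho$ and $t$. By \cite{LSS}, or by a Peierls argument, there is $\delta=\delta(\eps)>0$ with the following property: in any such process with marginals at least $1-\delta$, the origin starts an infinite path of good vertices with probability at least $1-\eps$.

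Fix $R$ so large that the union bound above is less than $\delta/2$, and freeze $r$, $M$, $u$ and $J$. Being blocked is a local event, and so is $\A_u$. Hence, for all $(\rho',t')$ close enough to $(\rho,t)$, every coarse vertex is good with probability at least $1-\delta$, and $\P_{\rho',t'}(\A_u)\geq\theta(\rho,t)-\eps$.

Suppose that $w$ is good, that $a\in\Pi\cap B_r(w)$, and that $\A_u(a)$ occurs. For each direction $\mathbf e$, the point $a$ is joined to some $a'=a+jM\mathbf e\in\Pi$ with $M\leq jM\leq r$. Since $M>u$, this connection implies $\A_u(a')$. Repeating the step, we join $a$ to a point $a''\in\Pi\cap B_r(w+R\mathbf e)$ for which $\A_u(a'')$ occurs.

Consequently, if $\A_u$ occurs and the origin starts an infinite path of good vertices, then $0\lr\infty$. It follows that
\[
\theta(\rho',t')\geq\theta(\rho,t)-2\eps
\]
for all $(\rho',t')$ near $(\rho,t)$, which proves continuity.

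Finally, $\theta(\rho,\cdot)$ is non-decreasing, so it vanishes on $[0,t_c(\rho))$ as well as at $0$. If $t_c(\rho)<1$, continuity gives $\theta(\rho,t_c(\rho))=0$. \qed

\end{document}
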